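\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.9cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Condensation into a single peakon for the periodic\\ Stochastic Camassa-Holm equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that transport noise drives every nonzero periodic solution of the Stochastic Camassa-Holm (SCH) equation with nonnegative momentum to a single peakon, with probability one. This holds for an open and dense set of noises, which contains every non-degenerate noise and every homogeneous noise without a shorter period, however weak. The height of the peakon is $e^{\kappa t/2+o(t)}$, where $\kappa$ is the mean square gradient of the noise, while the rest of the velocity profile has size $e^{o(t)}$. Without noise no such convergence takes place. For these noises and data, this settles the periodic form of a conjecture of Crisan and Holm, and shows that the emergent wave train has exactly one member.
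\end{abstract}

\section{The deterministic Camassa-Holm (CH) equation on the circle}

Fix $L>0$ and let $\T=\mathbb{R}/L\mathbb{Z}$. For a periodic shallow water wave with velocity $u$ and momentum density $m=u-u_{xx}$, the CH equation of \cite{CH} reads
\begin{equation}\label{CH}
m_t+(\partial_xm+m\partial_x)u=0,\qquad u=K*m,\qquad K(x)=\frac{\cosh(x-L/2)}{2\sinh(L/2)}\quad(0\le x\le L).
\end{equation}
Its Hamiltonian is $\frac12\ip{m}{K*m}=\frac12\|u\|_{H^1}^2$, where $\ip mf=\int f\,dm$. When $m$ is a sum of $n$ Dirac masses, $u$ is a train of $n$ \emph{peakons} $p_aK(x-q_a)$.

We work with nonnegative momentum. Let $\cM$ be the set of nonzero finite nonnegative measures on $\T$, with the weak topology, and let $\cP\subset\cM$ be the compact set of probability measures. For $m\in\cM$ we write
\[
M=m(\T),\qquad \rho=m/M\in\cP .
\]
We set $K'(0)=0$. Then $u_x:=K'*m$ is defined at every point, it is the mean of the one-sided derivatives of $u$, and $|u_x|\le M/2$. The weak form of \eqref{CH}, which covers both smooth waves and peakons, is
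\[
\frac{d}{dt}\ip mf=\ip m{[u,f]},\qquad [v,f]:=vf_x-v_xf .
\]

\begin{remark}[The line and the circle]
On the real line, spatially decaying solutions of CH split into a train of peakons. This was observed in \cite{CH} and proved by Eckhardt and Teschl \cite{ET}. On the circle the fast peakons cannot escape from the slow ones. Smooth solutions whose momentum changes sign break in finite time \cite{McK1,McK2}. Those with positive momentum move on isospectral tori \cite{CM}, and no peakon emerges from them. Our main result, Theorem \ref{main}, shows that an arbitrarily weak noise reverses the last statement.
\end{remark}

\subsection{Conserved quantities that count peakons}

For a vector field $v$ on $\T$ and a kernel $\Phi$ on $\T^n$, put
\[
\partial_v=\sum_{a=1}^nv(x_a)\partial_{x_a},\qquad
D_v\ip{m^{\otimes n}}{\Phi}=\Big\langle m^{\otimes n},\ \partial_v\Phi-\sum_{a=1}^nv_x(x_a)\Phi\Big\rangle ,
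\]
and extend $D_v$ to functions of such integrals by the chain rule. Thus $D_u$ is the time derivative along CH. If $v\in C^3(\T)$ has flow $\varphi_s$, then $D_v$ is the derivative along the curve $m_s$ given by $\ip{m_s}f=\ip m{(f\circ\varphi_s)/\partial_x\varphi_s}$.

Label $n$ points of $\T$ in cyclic order, $x_1\le\dots\le x_n\le x_{n+1}=x_1+L$, and let $d_a=x_{a+1}-x_a$ be the gaps. Define
\[
\Phi_n=\prod_{a=1}^n2\sinh\frac{d_a}2,\qquad I_n(m)=\ip{m^{\otimes n}}{\Phi_n},\qquad J_n(m)=\frac{I_n(m)}{M^n}=I_n(\rho).
\]
The kernel $\Phi_n$ is continuous and symmetric, and $I_n(m)>0$ if and only if the support of $m$ has at least $n$ points. At distinct points,
\begin{equation}\label{Bv}
\partial_v\Phi_n-\sum_av_x(x_a)\Phi_n=\Phi_nB_v,\qquad B_v=\sum_{a=1}^nb_v(x_a,x_{a+1}),
\end{equation}
where
\[
b_v(x,y)=\frac12\coth\Big(\frac{y-x}2\Big)\big(v(y)-v(x)\big)-\frac12\big(v_x(x)+v_x(y)\big).
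\]
We therefore set $D_vI_n=\ip{m^{\otimes n}}{\Phi_nB_v}$. Here and below, a kernel containing the factor $\Phi_n$ is zero when two points coincide.

Up to constant factors, the $I_n$ are the Taylor coefficients of the Floquet discriminant of the CH isospectral problem, so their conservation is classical \cite{CM,EK}. We include a direct proof that applies to measures.

\begin{lemma}[Conservation laws]\label{cons}
$D_uI_n(m)=0$ for all $n\ge1$ and $m\in\cM$.
\end{lemma}

\begin{proof}
We have $I_1=2\sinh(L/2)M$, and $D_uM=-\ip m{u_x}=0$ because $K'$ is odd. Let $n\ge2$. By linearity in $u$, the number $D_uI_n$ is the integral of $\Phi_n(x)B_{K(\cdot-z)}(x)$ against $m^{\otimes n}(dx)\,m(dz)$. One checks that $b_v=0$ for $v=e^{\pm x}$. Hence only the gaps whose closure contains $z$ contribute.

If $z=x_a$, the one-sided derivatives $\pm\frac12$ of $K(\cdot-z)$ at $z$ are replaced by $0$. The two adjacent gaps then contribute $\frac14$ and $-\frac14$, which cancel.

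Otherwise $z$ divides a gap into a left part of length $s>0$ and a right part of length $t>0$. On this gap $K(\cdot-z)$ equals $-\sinh((\cdot-z)_+)$ plus a combination of $e^{\pm x}$. Thus
\[
\Phi_n(x)B_{K(\cdot-z)}(x)=\Phi_n(x)\,\frac{\sinh((s-t)/2)}{2\sinh((s+t)/2)}
=\frac14\,\Phi_{n+1}(x,z)\Big(\coth\frac t2-\coth\frac s2\Big).
\]
This kernel is bounded. When it is symmetrized over the $n+1$ points, the last factor telescopes to zero.
\end{proof}

\subsection{Sweeping Lemma: the mechanism for condensation}

Let $|x|$ be the distance from $x$ to $0$ in $\T$. In this subsection the positive constants $c,C$ depend only on $L$, and $C_\eta$ may also depend on a parameter $\eta$. The function $k=K(0)-K$ satisfies $c|x|\le k(x)\le|x|/2$. We define the \emph{width} of $m$ by
\begin{equation}\label{width}
w=\iint k(x-y)\,\rho(dx)\rho(dy)=K(0)-\frac{\|u\|_{H^1}^2}{M^2}=\frac{J_2}{4\sinh(L/2)} .
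\end{equation}
It vanishes exactly at single peakons. With $\omega=2\pi/L$, we define the \emph{centre} $q\in\T$ by $\omega q=\arg\ip\rho{e^{\mathrm i\omega x}}$, whenever this Fourier coefficient is not zero.

\begin{lemma}[Distance to a peakon]\label{dist}
There is $w_0>0$ such that, if $w\le w_0$, then $|\ip\rho{e^{\mathrm i\omega x}}|\ge\frac12$ and
\begin{equation}\label{moment}
w\le\ip\rho{|\cdot-q|}\le Cw .
\end{equation}
Moreover $r=u-MK(\cdot-q)$ satisfies $cMw\le\|r\|_\infty\le CMw$ and $\|r\|_{H^1}^2\le CM^2w$.
\end{lemma}

\begin{proof}
There is a point $y$ with $\ip\rho{k(\cdot-y)}\le w$, so $\ip\rho{|\cdot-y|}\le Cw$. Hence $\ip\rho{e^{\mathrm i\omega x}}=e^{\mathrm i\omega y}+O(w)$ and $|q-y|\le Cw$. This gives the upper bound in \eqref{moment}. The lower bound follows from $k(x-y)\le\frac12(|x-q|+|y-q|)$.

Since $K$ is Lipschitz, $\|r\|_\infty\le CMw$. Also $-r(q)=M\ip\rho{k(\cdot-q)}\ge cMw$. Finally, expanding the square gives $\|r\|^2_{H^1}=M^2\big(2\ip\rho{k(\cdot-q)}-w\big)$.
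\end{proof}

A small width may be due to a large amount of momentum very close to the peak, or to a small amount far from it. For $0<w\le w_0$, the share of the second kind is measured by
\[
\zeta=\frac1w\ip\rho{k(\cdot-q)^2}.
\]

\begin{lemma}[Sweeping Lemma]\label{sweep}
If $w\le w_0$, then $D_uq=M(K(0)+O(w))$. For every $\eta>0$ there is $\phi\in C^\infty(\T)$, vanishing near $0$, such that the functional $R=\ip\rho{\phi(\cdot-q)}/(Mw)$ satisfies
\begin{equation}\label{virial}
|R|\le C_\eta/M,\qquad D_uR\ge\zeta-C\eta-C_\eta w\qquad\text{whenever }0<w\le w_0 .
\end{equation}
\end{lemma}

\begin{proof}
By translation we may compute at a measure with $q=0$. Differentiating the identity $\ip m{\sin\omega(\cdot-q)}=0$ and using Lemma \ref{dist}, we get
\[
D_uq=\frac{\ip\rho{\omega u\cos\omega x-u_x\sin\omega x}}{\omega\ip\rho{\cos\omega x}}=M\big(K(0)+O(w)\big).
\]

On $(0,L)$ the smooth function $\eta/k-1$ is positive near both ends and has integral $+\infty$. Cut it off close to the ends, and subtract a nonnegative bump function so as to make its integral zero. Taking a primitive, we obtain $\psi\in C_c^\infty(0,L)$ with $\psi'\le\eta/k-1$. Put $\phi=k\psi$. Then
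\[
k'\phi-k\phi'=-k^2\psi'\ge k^2-\eta k .
\]
By \eqref{moment}, $\rho(\operatorname{supp}\phi)\le C_\eta w$, which gives the bound on $R$.

For $x\in\operatorname{supp}\phi$ and all $y$, we have $|K'(x-y)-K'(x)|\le C_\eta|y|$. So on $\operatorname{supp}\phi$ the functions $(u-D_uq)/M$ and $u_x/M$ differ from $-k$ and $-k'$ by at most $C_\eta w$. Since $D_uM=D_uw=0$, it follows that
\[
D_uR=\frac{\ip\rho{(u-D_uq)\phi'-u_x\phi}}{Mw}\ge\frac{\ip\rho{k^2-\eta k}-C_\eta w^2}{w}\ge\zeta-C\eta-C_\eta w .\qedhere
\]
\end{proof}

\begin{remark}
By \eqref{virial}, the time average of $\zeta$ is small for a tall and narrow solution. The momentum responsible for the width is swept to the peak and spends most of its time there. On that small scale a smooth random displacement is nearly affine, so it divides $w$ by the same factor by which it multiplies $M$. Growth of $M$ should therefore force $w$ to zero.

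Conserved quantities were used to control the distance to a periodic peakon by Lenells \cite{Len}. The transport of perturbations towards the peak was studied by Madiyeva and Pelinovsky \cite{MP}, who showed that it makes the deterministic peakon unstable in $W^{1,\infty}$.
\end{remark}

\section{The Stochastic Camassa-Holm (SCH) equation on the circle}

The SCH equation of \cite{Holm,HT,CrH} is
\begin{equation}\label{SCH}
\sd m+(\partial_xm+m\partial_x)\Big(u\,dt+\sum_i\xi^i(x)\circ dW^i_t\Big)=0,\qquad u=K*m,
\end{equation}
where the $W^i$ are independent Brownian motions. The family $\xi=(\xi^i)_{i\ge1}$ is taken in the Banach space
\[
\cX=\Big\{\xi:\ \|\xi\|^2=\sum_i\|\xi^i\|^2<\infty\Big\},\qquad \|\xi^i\|=\|\xi^i\|_{C^3(\T)} .
\]
Finite families are included by adding zero fields. The rate in our results is
\begin{equation}\label{kappa}
\kappa=\frac1L\sum_i\int_\T(\xi^i_x)^2\,dx .
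\end{equation}

By a \emph{solution} we mean a continuous adapted $\cM$-valued process $(m(t))_{t\ge0}$, on some filtered probability space carrying the $W^i$, which starts from a given $m_0\in\cM$ and satisfies the It\^o form of \eqref{SCH}:
\begin{equation}\label{weak}
\sd\ip mf=\Big\langle m,\ [u,f]+\frac12\sum_i[\xi^i,[\xi^i,f]]\Big\rangle dt+\sum_i\ip m{[\xi^i,f]}\,dW^i_t,\qquad f\in C^2(\T).
\end{equation}
Our results apply to every solution, so uniqueness will not be needed.

\begin{remark}[Earlier work on SCH]
Crisan and Holm \cite{CrH} studied wave breaking for constant $\xi^i$, and conjectured that at large times the solutions of SCH become trains of peakons moving along random paths. They worked on the line. Bendall, Cotter and Holm \cite{BCH} examined peakon formation numerically on the circle, including the case of positive momentum, in which no wave breaks.

The rigorous theory includes local well-posedness \cite{ABD,ART}, global dissipative solutions for a closely related transport noise \cite{GHKP}, and long-time results for models with damping and diffusion \cite{APT}. We know of no earlier description of the long-time behaviour of \eqref{SCH} on the circle for non-constant $\xi^i$.
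\end{remark}

\subsection{It\^o calculus and existence of solutions for the SCH equation}

We write
\[
D_i=D_{\xi^i},\qquad \cL=\frac12\sum_iD_i^2,\qquad \Gamma(F)=\sum_i(D_iF)^2,\qquad \cG=D_u+\cL .
\]
A non-constant noise destroys the conservation of the $I_n$. However, it changes their logarithms at a rate which is bounded independently of both $m$ and $n$.

\begin{lemma}[Evolution of the conserved quantities]\label{ito}
Let $F$ be a $C^2$ function of finitely many of the functionals $I_n$ and $\ip mf$, $f\in C^2(\T)$. Every solution satisfies
\begin{equation}\label{itoF}
\sd F=\cG F\,dt+\sum_iD_iF\,dW^i_t .
\end{equation}
The functionals $D_iI_n$ and $D_i^2I_n$ are continuous on $\cM$ and vanish where $I_n$ does. Where $I_n>0$,
\begin{equation}\label{unif}
|D_i\log I_n|\le C\|\xi^i\|,\qquad|D_i^2\log I_n|\le C\|\xi^i\|^2,
\end{equation}
with $C$ depending only on $L$. Almost surely, $I_n(m(t))$ vanishes either for all $t$ or for no $t$.
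\end{lemma}

\begin{proof}
Let $v=\xi^i$. With $d=y-x$ we have
\[
b_v(x,y)=\frac d2\coth\frac d2\int_0^1v_x(x+sd)\,ds-\frac12\big(v_x(x)+v_x(y)\big).
\]
This function is $C^2$ on the strip $0\le d\le L$ and vanishes at $d=0$. The field $v(x)\partial_x+v(y)\partial_y$ is tangent to $\{d=0\}$, so $\partial_vb_v$ is $C^1$ and also vanishes there. Hence $|b_v|\le C\|v\|d$ and $|\partial_vb_v|\le C\|v\|^2d$. The gaps add up to $L$, so $|B_v|\le C\|v\|$ and $|\partial_vB_v|\le C\|v\|^2$ for every $n$.

The kernels of $D_vI_n$ and $D_v^2I_n$ are $\Phi_nB_v$ and $\Phi_n(B_v^2+\partial_vB_v)$. They are continuous on $\T^n$. If $I_n>0$ and $\pi_n$ is the probability measure $\Phi_nm^{\otimes n}/I_n$, then
\begin{equation}\label{var}
D_v\log I_n=\ip{\pi_n}{B_v},\qquad D_v^2\log I_n=\ip{\pi_n}{\partial_vB_v}+\operatorname{Var}_{\pi_n}(B_v).
\end{equation}
This proves \eqref{unif}.

By \eqref{weak} and the product rule, \eqref{itoF} holds for $F=\ip{m^{\otimes n}}\Phi$ when $\Phi$ is a trigonometric polynomial. By density it holds for $\Phi\in C^2(\T^n)$. Apply it to $\Phi_n\Theta_\varepsilon$, where $\Theta_\varepsilon=\prod_a\theta(d_a/\varepsilon)$ and $\theta$ is smooth, zero near $0$ and equal to $1$ on $[1,\infty)$. We have
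\[
|\partial_ud_a|\le Md_a,\qquad|\partial_vd_a|\le C\|v\|d_a,\qquad|\partial_v^2d_a|\le C\|v\|^2d_a .
\]
So $\partial_u\Theta_\varepsilon$, $\partial_v\Theta_\varepsilon$ and $\partial_v^2\Theta_\varepsilon$ are bounded by $C_nM$, $C_n\|v\|$ and $C_n\|v\|^2$, uniformly in $\varepsilon$. At each point they vanish for small $\varepsilon$. Also $|B_u|\le C_nM$. Dominated convergence, for ordinary and stochastic integrals, gives \eqref{itoF} for $F=I_n$. The general case follows from It\^o's formula.

Finally, by Lemma \ref{cons} and \eqref{unif}, $I_n(m(t))$ solves a linear stochastic equation with bounded coefficients. So it equals $I_n(m_0)$ times a positive process.
\end{proof}

\begin{proposition}[Global solutions]
For every $\xi\in\cX$ and $m_0\in\cM$, a solution exists.
\end{proposition}

\begin{proof}
We approximate by peakons, as is done in the deterministic case in \cite{CLP}. If $m_0$ is a finite sum of Dirac masses, consider the peakon equations of \cite{HT},
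\[
\sd q_a=u(q_a)\,dt+\sum_i\xi^i(q_a)\circ dW^i_t,\qquad
\sd p_a=-p_a\Big(u_x(q_a)\,dt+\sum_i\xi^i_x(q_a)\circ dW^i_t\Big).
\]
Their It\^o coefficients are locally Lipschitz while the $q_a$ are distinct, and $m=\sum p_a\delta_{q_a}$ satisfies \eqref{weak}. The coefficients of $\log M$ are bounded. Those of $\log p_a$ and $\log d_a$ are bounded by $C(1+M)$. Hence there is neither explosion nor collision.

For general $m_0$, take such measures converging weakly to $m_0$. The bounds on the coefficients of $\log M$ are uniform, and the coefficients of $\ip mf$ are bounded by $C_f(M+M^2)$. The sets $\{|\log M|\le a\}$ are compact, so the laws of $(m,W)$ are tight on path space. All the coefficients in \eqref{weak} are continuous on $\cM$. For the nonlinear one this holds because
\[
\ip m{[u,f]}=\iint\Big(K(x-y)f_x(x)-\tfrac12K'(x-y)\big(f(x)-f(y)\big)\Big)m(dx)\,m(dy)
\]
has a continuous kernel. Under any limit law, therefore, $\ip mf$ minus its drift is a local martingale whose quadratic variation and covariations with the $W^i$ are those prescribed by \eqref{weak}. This identifies it with the stochastic integral in \eqref{weak}.
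\end{proof}

Since $|u_x|\le M/2$, these solutions never break. We now turn to their behaviour as $t\to\infty$.

\subsection{Capture estimates for SCH}

In this subsection the noise is arbitrary. Constants may depend on $L$ and on an upper bound for $\|\xi\|$. A tall peakon travels quickly around the circle, and this averages the coefficients of the noise. We express the averaging by adding small correctors to Lyapunov functions, which is a standard device; see \cite{Kh} for Lyapunov methods.

\begin{lemma}[Drifts near a tall peakon]\label{drift}
On the set $\{w\le w_0,\ M\ge1\}$ the following hold, and \eqref{itoF} applies to each of the functionals named.
\begin{enumerate}[(a)]
\item Let $g\in C^1(\T)$ have mean $\bar g$. There is a functional $Z_g$ with
\[
|Z_g|\le C/M,\qquad\Gamma(Z_g)\le C/M^2,\qquad\cG Z_g=g(q)-\bar g+O(w+M^{-1}),
\]
where the constants also depend on $\|g\|_{C^1}$.
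\item Put $g_1=-\frac12\sum\xi^i\xi^i_{xx}$ and $g_2=\sum(\xi^i_x)^2$, so that $\bar g_1=\kappa/2$ and $\bar g_2=\kappa$. Then $\cG\log M=g_1(q)+O(w)$ and $\Gamma(\log M)=g_2(q)+O(w)$. Consequently $X=\log M-Z_{g_1}$ satisfies
\[
\cG X=\kappa/2+O(w+M^{-1}),\qquad\Gamma(X)\le C .
\]
\item There is $C_1$, independent of $\eta$, such that for $w>0$ the functionals $Y_\pm=\pm\log(Mw)-C_1R$ satisfy
\[
\cG Y_\pm\le C\eta+C_\eta(w+M^{-1}),\qquad\Gamma(Y_\pm)\le C_\eta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|\ip\rho{e^{\mathrm i\omega x}}|\ge\frac12$, the centre is a smooth function of two linear functionals of $m$, and $|D_i^jq|\le C\|\xi^i\|^j$ for $j=1,2$.

(a) Let $\chi\in C^2(\T)$ solve $K(0)\chi'=g-\bar g$ with $\chi(0)=0$, and put $Z_g=\chi(q)/M$. By Lemma \ref{sweep}, $D_uZ_g=g(q)-\bar g+O(w)$. By \eqref{unif}, $|D_i^jZ_g|\le C\|\xi^i\|^j/M$.

(b) Let $v=\xi^i$. For $n=1$ we have $B_v=-v_x$ and $\partial_vB_v=-vv_{xx}$, and $\pi_1=\rho$. So the claim follows from \eqref{var}, \eqref{moment} and (a).

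(c) For $n=2$ we have $B_v(x,y)=b_v(x,y)+b_v(y,x+L)$ on the strip $x\le y\le x+L$. On both edges of the strip $B_v=-v_x(x)$. Since $\partial_v$ is tangent to the edges, $\partial_vB_v=-vv_{xx}(x)$ there. Thus $B_v$ and $\partial_vB_v$ are Lipschitz on $\T^2$, with constants $C\|v\|$ and $C\|v\|^2$. We compare them with their values at $(q,q)$. As $\pi_2=k(x-y)\rho(dx)\rho(dy)/w$, formula \eqref{var} gives
\begin{align*}
\big|D_v^2\log I_2+vv_{xx}(q)\big|&\le C\|v\|^2\ip{\pi_2}{|x-q|+|y-q|}\\
&\le\frac{C\|v\|^2}w\iint\big(|x-q|+|y-q|\big)^2\rho(dx)\rho(dy)\le C\|v\|^2\zeta .
\end{align*}
Now $Mw=I_2/(2I_1)$, so the terms $vv_{xx}(q)$ cancel against those in (b). With Lemma \ref{cons} we obtain
\begin{equation}\label{Mw}
|\cG\log(Mw)|\le C_1(\zeta+w).
\end{equation}

Next let $V=\ip\rho{\phi(\cdot-q)}$, so that $R=V/(Mw)$. Formula \eqref{itoF} holds for $V$, as one sees by applying it to each term of the rapidly convergent Fourier series of $\phi$. For $j=0,1,2$, the number $D_i^jV$ is the $\rho$-integral of a function which is supported in $q+\operatorname{supp}\phi$ and bounded by $C_\eta\|\xi^i\|^j$. So $|D_i^jV|\le C_\eta\|\xi^i\|^jw$ by \eqref{moment}. By \eqref{unif}, it follows that $|D_i^jR|\le C_\eta\|\xi^i\|^j/M$. The Sweeping Lemma now gives
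\[
\cG R\ge\zeta-C\eta-C_\eta(w+M^{-1}).
\]
Combining this with \eqref{Mw} proves (c).
\end{proof}

We call
\[
\cC=\{M(t)\to\infty\text{ and }w(t)\to0\text{ as }t\to\infty\}
\]
the event of \emph{condensation}.

\begin{proposition}[Capture by a tall peakon]\label{capture}
Let $\xi\in\cX$ and suppose that $\kappa\ge\kappa_0>0$.
\begin{enumerate}[(a)]
\item For each $\varepsilon>0$ there are $M_*,w_*>0$, depending only on $\varepsilon$, $L$, $\kappa_0$ and an upper bound for $\|\xi\|$, such that for every solution and every finite stopping time $\tau$,
\[
\mathbb P(\cC\mid\cF_\tau)\ge1-\varepsilon\qquad\text{on }\{M(\tau)\ge M_*,\ w(\tau)\le w_*\}.
\]
\item Almost surely on $\cC$, we have $t^{-1}\log M\to\kappa/2$ and, if $w(0)>0$, also $t^{-1}\log(Mw)\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{ito}, $w$ is either always positive or identically zero. We treat the first case. In the second, the same argument applies with $X$ alone.

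(a) Choose first $\eta$, and then $w_1\le w_0$ and $M_1\ge1$, so that on $U=\{w\le w_1,\ M\ge M_1\}$
\[
\cG X\ge3\kappa_0/8,\qquad\cG Y_+\le\kappa_0/8,\qquad|Z_{g_1}|+C_1|R|\le1 .
\]
On $U$ the functionals $-X$ and $Y_+-X$ differ by at most $1$ from $-\log M$ and $\log w$, respectively. Both have drift at most $-\kappa_0/4$, and both have $\Gamma\le C_2$ for some constant $C_2$.

A continuous martingale with $N_0=0$ and $\langle N\rangle_t\le C_2t$ satisfies the exponential inequality
\[
\mathbb P\Big(\sup_{t\ge0}\,(N_t-\kappa_0t/8)\ge a\Big)\le e^{-\kappa_0a/(4C_2)} .
\]
Choose $a>0$ so that the right side is at most $\varepsilon/2$. Apply the inequality, conditionally on $\cF_\tau$, to the two martingale parts stopped on leaving $U$. With conditional probability at least $1-\varepsilon$,
\[
\log\frac{M(\tau+t)}{M(\tau)}\ge\frac{\kappa_0t}8-a-2,\qquad\log\frac{w(\tau+t)}{w(\tau)}\le a+2-\frac{\kappa_0t}8
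\]
up to the exit time. Take $M_*=M_1e^{a+3}$ and $w_*=w_1e^{-a-3}$. Then these inequalities prevent any exit, and they imply $\cC$.

(b) On $\cC$, Lemma \ref{drift} applies from some time on, and $w+M^{-1}\to0$. For $F=X$ or $Y_\pm$, the martingale $\sum_i\int1_{\{w\le w_0,\,M\ge1\}}D_iF\,dW^i$ has quadratic variation $O(t)$, so it is $o(t)$ almost surely. Hence $t^{-1}\log M\to\kappa/2$ and $\limsup t^{-1}|\log(Mw)|\le C\eta$. Let $\eta\to0$ along a sequence.
\end{proof}

\subsection{Global estimates and condensation for SCH}

It remains to bring an arbitrary solution into the region of capture. The CH drift is of order $M$ relative to the noise, and $M$ is unbounded. We therefore use Lyapunov functionals built from the $J_n$, on which the drift has no effect. We construct them for two kinds of noise.
\begin{itemize}
\item A family $\xi\in\cX$ is \emph{complete} (or non-degenerate) if the linear span of the $\xi^i$ is dense in $C^1(\T)$.
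\item A family $\xi\in\cX$ is \emph{balanced} if $\sum(\xi^i)^2$ and $\sum(\xi^i_x)^2$ do not depend on $x$, and the $\xi^i$ separate the points of $\T$.
\end{itemize}
In both cases $\kappa>0$, and both properties survive multiplication of $\xi$ by any nonzero constant. Every homogeneous noise, that is, one whose covariance $\sum\xi^i(x)\xi^i(y)$ is a function of $x-y$, is balanced if this function has minimal period $L$. The simplest example is the pair $\xi^1=\cos\omega x$, $\xi^2=\sin\omega x$.

\begin{lemma}[Critical points of the width]\label{crit}
Let $\xi$ be complete, and let $\rho\in\cP$ satisfy $w>0$ and $\Gamma(w)=0$. Then $\rho$ either has constant density, or consists of $n\ge2$ equal and equally spaced atoms. In both cases $\cL w<0$ at $\rho$.
\end{lemma}

\begin{proof}
Put $u=K*\rho$ and $E=\ip\rho u=K(0)-w$. At $m=\rho$, differentiating \eqref{width} gives
\[
D_vw=-2\ip\rho{vu_x-v_x(u-E)} .
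\]
By completeness this vanishes for all $v\in C^1(\T)$. So the measure $\gamma=(u-E)\rho$ satisfies $\gamma_x=-u_x\rho$ in the sense of distributions. In particular $\gamma$ is a bounded function.

On the open set $O=\{u\ne E\}$ the measure $\rho$ thus has a locally bounded density, $\gamma$ is locally Lipschitz, and
\[
\big((u-E)\gamma\big)_x=u_x\gamma-(u-E)u_x\rho=0 .
\]
Since $E$ is an average of $u$, we have $O\ne\T$. The function $(u-E)\gamma$ tends to zero at the ends of each component of $O$, so it vanishes on $O$. Hence $\rho(O)=0$. It follows that $u=E$ on $\operatorname{supp}\rho$, that $\gamma=0$, and that $u_x\rho=0$.

If $\operatorname{supp}\rho=\T$, then $u$ and $\rho$ are constant. Otherwise, on each gap of the support, with length $d$ and midpoint $\bar x$, we have $u=E\cosh(x-\bar x)/\cosh(d/2)$. In particular $u\le E$ everywhere. At the right end $y$ of a gap,
\[
u_x(y-)=E\tanh(d/2)>0\ge u_x(y+),
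\]
so $y$ is an atom. Then $u_x\rho=0$ gives $u_x(y+)=-E\tanh(d/2)$. Thus another gap begins at $y$, and it has the same length. Repeating this, we find that $\rho$ consists of $n$ equal and equally spaced atoms. Here $n\ge2$, because $w>0$.

For the last assertion, let $\rho_s$ be the normalization of the curve $m_s$ generated by $\xi^i$ from $\rho$, and let $E(s)=\|K*\rho_s\|_{H^1}^2$. Then $D_i^2w=-E''(0)$.

If $\rho$ has constant density, then $E(s)=1/L+\|K*(\rho_s-\rho)\|^2_{H^1}$ and $\partial_s\rho_s=-2\xi^i_x/L$ at $s=0$. So $E''(0)\ge0$, strictly if $\xi^i$ is not constant.

In the atomic case, let $d_a(s)$ be the gaps of $\rho_s$. Let $h_s$ equal $1$ at the atoms and solve $h_{xx}=h$ between them. Then
\[
\|h_s\|_{H^1}^2=S(s):=2\sum_a\tanh\frac{d_a(s)}2,\qquad 1=\ip{\rho_s}{h_s}^2=(K*\rho_s,h_s)_{H^1}^2\le E(s)S(s),
\]
with equality at $s=0$, where $u=Eh_0$. Since the gaps are equal at $s=0$ and their sum is fixed, $S'(0)=0$ and
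\[
S''(0)=\frac12\tanh''\Big(\frac L{2n}\Big)\sum_ad_a'(0)^2\le0 .
\]
Hence $E''(0)\ge-S''(0)/S(0)^2\ge0$, strictly if $\xi^i$ is not constant on the atoms.

In each case, completeness provides an index $i$ for which the inequality is strict.
\end{proof}

We shall use two elementary facts. First, if $f$ and $g\ge0$ are continuous on a compact set, and $f>0$ wherever $g=0$, then
\begin{equation}\label{compact}
\min\,(f+Ag)>0\qquad\text{for all large }A.
\end{equation}
Second, let $F$ be a $C^2$ function of finitely many $I_n$, defined near $\cP$. By Lemma \ref{ito}, $v\mapsto D_v^2F(\rho)$ is a quadratic form bounded by $C_F\|v\|^2$, uniformly in $\rho\in\cP$. By polarization, the operators associated with two families satisfy
\begin{equation}\label{open}
\sup_\cP|\cL_\xi F-\cL_{\tilde\xi}F|\le C_F\,\|\xi-\tilde\xi\|\,\big(\|\xi\|+\|\tilde\xi\|\big).
\end{equation}

\begin{lemma}[A Lyapunov functional for the shape]\label{shape}
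Let $\xi$ be complete or balanced, and let $\varepsilon>0$. There is a smooth function $F$ of finitely many $J_n$, bounded on $\cM$, such that $\cG F=\cL F\le-2$ on $\{w\ge\varepsilon\}$.
\end{lemma}

\begin{proof}
For such $F$ we have $D_uF=0$, and $\cL F$ depends only on $\rho$. It is enough to make $\cL F$ strictly negative on the compact set $Q=\{\rho\in\cP:w\ge\varepsilon\}$, and then to multiply $F$ by a constant.

If $\xi$ is complete, take $F=-e^{-Aw}$. Then $\cL F=Ae^{-Aw}\big(\cL w-\frac A2\Gamma(w)\big)$. This is negative on $Q$ for large $A$, by Lemma \ref{crit} and \eqref{compact}.

Now let $\xi$ be balanced. Then $\sum\xi^i\xi^i_x=0$ and $-\sum\xi^i\xi^i_{xx}=\sum(\xi^i_x)^2=\kappa$. By \eqref{var} with $n=1$,
\begin{equation}\label{logM}
\cL\log M\ge\kappa/2 .
\end{equation}
Let $\ell_n=\cL\log J_n$, which is a bounded function on $\{J_n>0\}$. By \eqref{unif} and \eqref{logM}, $\ell_n\le C\|\xi\|^2-n\kappa/2$. So there is $n_0\ge2$ with
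\begin{equation}\label{top}
\ell_{n_0}<0\qquad\text{on }\{J_{n_0}>0\}.
\end{equation}

Next suppose that $m$ consists of exactly $n\ge2$ atoms, with masses $p_a$ and positions $q_a$. Then $I_n=n!\prod_a2p_a\sinh(d_a/2)$. Along the curves $m_s$ we have $D_iq_a=\xi^i(q_a)$ and $D_i\log p_a=-\xi^i_x(q_a)$. Hence $\cL d_a=0$ and $\cL\log p_a=\kappa/2$. Together with \eqref{logM}, this gives
\begin{equation}\label{stratum}
\ell_n\le-\sum_{a=1}^n\frac{\sum_i\big(\xi^i(q_{a+1})-\xi^i(q_a)\big)^2}{8\sinh^2(d_a/2)}<0,
\end{equation}
because the $\xi^i$ separate points.

We combine \eqref{top} and \eqref{stratum} by duality. Suppose that no finite linear combination of the functions $\cL\log(J_n+\alpha)$, with $n\ge2$ and $\alpha>0$, is strictly negative on $Q$. These functions are continuous. By the Hahn-Banach theorem, there is a probability measure $\mu$ on $Q$ which annihilates all of them. The function $\cL\log(J_n+\alpha)$ vanishes where $J_n=0$. Elsewhere it equals
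\[
\vartheta\,\ell_n+\tfrac12\vartheta(1-\vartheta)\,\Gamma(\log J_n),\qquad\vartheta=\frac{J_n}{J_n+\alpha}.
\]
Letting $\alpha\to0$, bounded convergence gives
\[
\int_{\{J_n>0\}}\ell_n\,d\mu=0\qquad\text{for every }n\ge2 .
\]
By \eqref{top}, $\mu(J_{n_0}>0)=0$. If $n\ge2$ and $\mu(J_{n+1}>0)=0$, then $\mu$-almost every $\rho$ with $J_n>0$ consists of exactly $n$ atoms, so \eqref{stratum} gives $\mu(J_n>0)=0$. Descending in $n$, we reach $\mu(J_2>0)=0$. This is impossible, since $J_2>0$ on $Q$.
\end{proof}

\begin{lemma}[The total momentum is unbounded]\label{growth}
Every complete or balanced family has a neighbourhood in $\cX$ such that, for $\xi$ in this neighbourhood, every solution satisfies $\limsup_{t\to\infty}M(t)=\infty$ almost surely.
\end{lemma}

\begin{proof}
We first check two properties of complete and of balanced families.
\begin{enumerate}[(i)]
\item For each $x$, the sequences $(\xi^i(x))_i$ and $(\xi^i_x(x))_i$ are linearly independent.
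\item There are $A\ge1$ and $c>0$ with $\cL M^A\ge cM^A$ on $\cM$.
\end{enumerate}
For complete families (i) is immediate. For balanced ones the two sequences are nonzero and orthogonal. For (ii), write
\[
\cL M^A=AM^A\big(\cL\log M+\tfrac A2\Gamma(\log M)\big),
\]
where the last factor depends only on $\rho$. In the balanced case use \eqref{logM}. In the complete case, $\Gamma(\log M)=\sum\ip\rho{\xi^i_x}^2$ vanishes only if $\rho$ has constant density. There $\cL\log M=\kappa>0$ by \eqref{var}, so \eqref{compact} applies.

Both properties persist under small changes of $\xi$, the first by compactness of $\T$ and the second by \eqref{open}. We show that they imply the conclusion.

Let $\sigma=(\sum(\xi^i)^2)^{1/2}>0$, write $\xi^i=\sigma\nu^i$, and let a dot denote $\sigma\partial_x$. Since $\sum(\nu^i)^2=1$, we have $-\sum\nu^i\ddot\nu^i=\sum(\dot\nu^i)^2$. Therefore
\[
[\xi^i,\sigma]=-\sigma\dot\nu^i,\qquad\sum_i[\xi^i,[\xi^i,\sigma]]=\sigma\sum_i\big((\dot\nu^i)^2-\nu^i\ddot\nu^i\big)=2\sigma\sum_i(\dot\nu^i)^2 .
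\]
Put $\tilde M=\ip m\sigma$ and $\tilde\rho=\sigma m/\tilde M$. By the Cauchy-Schwarz inequality and (i),
\[
\cL\log\tilde M=\sum_i\Big(\ip{\tilde\rho}{(\dot\nu^i)^2}-\frac12\ip{\tilde\rho}{\dot\nu^i}^2\Big)\ge\frac12\min_\T\sum_i(\dot\nu^i)^2=:c_1>0 .
\]
Also $|D_u\log\tilde M|\le CM$. Hence, for a large enough constant $\lambda$, the functional $G=\log\tilde M+\lambda M^A$ satisfies
\[
\cG G\ge c_1-CM+\lambda cM^A\ge c_1/2\qquad\text{on }\cM .
\]
On the event $\{\sup_tM<\infty\}$ the process $\Gamma(G)$ is bounded, so the martingale part of $G$ is $o(t)$ and $G\to\infty$ almost surely. But $G$ is bounded above on this event. The event therefore has probability zero.
\end{proof}

\begin{theorem}[Condensation for the Stochastic Camassa-Holm equation]\label{main}
There is an open and dense set $\cU\subset\cX$, containing all complete and all balanced families, with the following property. Let $\xi\in\cU$, and let $m$ be any solution of \eqref{SCH} with any initial momentum $m_0\in\cM$. Then the constant $\kappa$ in \eqref{kappa} is positive. Almost surely the centre $q(t)$ is defined for all large $t$, and the decomposition
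\[
u(x,t)=M(t)\,K\big(x-q(t)\big)+r(x,t)
\]
has these properties as $t\to\infty$.
\begin{enumerate}[(i)]
\item Almost surely $t^{-1}\log M(t)\to\kappa/2$. Moreover $(\log M(t)-\kappa t/2)/\sqrt{\kappa t}$ converges in law to a standard Gaussian variable.
\item Almost surely
\[
\|r(\cdot,t)\|_\infty\le e^{o(t)},\qquad\|r(\cdot,t)\|_{H^1}\le e^{\kappa t/4+o(t)} .
\]
In particular $u(\cdot+q(t),t)/M(t)\to K$ in $H^1(\T)$, exponentially fast. The first bound is sharp: $t^{-1}\log\|r(\cdot,t)\|_\infty\to0$, unless $m_0$ is a single Dirac mass.
\item The speed of the peakon is asymptotically its height. Almost surely, a continuous lift of $q$ to $\mathbb R$ satisfies
\[
\Big|q(t)-\int_0^tK(0)M(s)\,ds\Big|\le e^{o(t)} .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The set $\cU$.} Fix a complete or balanced family. Take an open neighbourhood of it on which $\|\xi\|$ is bounded, $\kappa$ is bounded away from zero, and Lemma \ref{growth} applies. Proposition \ref{capture}, with $\varepsilon=\frac12$, gives $M_*$ and $w_*$ which are valid throughout this neighbourhood. Lemma \ref{shape}, applied to the fixed family with $\varepsilon=w_*$, gives a functional $F$. By \eqref{open} we can shrink the neighbourhood so that
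\begin{equation}\label{lyap}
\cG F\le-1\qquad\text{on }\{w\ge w_*\}
\end{equation}
for all of its members. Let $\cU$ be the union of these neighbourhoods. It is dense, because replacing a far tail of any family by small nonzero multiples of all the trigonometric monomials makes it complete.

\emph{Condensation has probability one.} Let $\xi\in\cU$, let $\tau$ be a finite stopping time, and let $\tau'$ be the first time $t\ge\tau$ at which $w\le w_*$. By \eqref{lyap} and optional stopping,
\[
\mathbb E[\tau'-\tau\mid\cF_\tau]\le T:=\sup F-\inf F .
\]
This bound does not depend on $M(\tau)$. Since $\log M$ has bounded coefficients, it implies
\[
\mathbb E\big[\,|\log M(\tau')-\log M(\tau)|\ \big|\ \cF_\tau\big]\le C(T+\sqrt T)=:\beta .
\]
Given an integer $j$, take for $\tau$ the first time $t\ge j$ at which $M\ge M_*e^{2\beta}$. It is finite by Lemma \ref{growth}. By Markov's inequality, $M(\tau')\ge M_*$ with conditional probability at least $\frac12$. Applying Proposition \ref{capture}(a) at time $\tau'$, we obtain
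\[
\mathbb P(\cC\mid\cF_j)\ge\tfrac14\qquad\text{almost surely, for every }j .
\]
By L\'evy's zero-one law the left side tends to $1_\cC$ as $j\to\infty$. Hence $\mathbb P(\cC)=1$.

\emph{Rates.} Proposition \ref{capture}(b) and Lemma \ref{dist} now give the first part of (i) and all of (ii). By Lemma \ref{sweep}, $\cG q=K(0)M+O(1+Mw)$ for large $t$, and $\Gamma(q)$ is bounded. Since $Mw\le e^{o(t)}$, this gives (iii).

Finally, $w+M^{-1}$ decays exponentially. By Lemma \ref{drift}(a), the integral $\int^t(g(q)-\bar g)\,ds$ therefore has a finite limit almost surely, for $g=g_1$ and for $g=g_2$. Let $N$ be the martingale part of $\log M$. By Lemma \ref{drift}(b), both $\log M(t)-\kappa t/2-N_t$ and $\langle N\rangle_t-\kappa t$ have finite limits almost surely. The central limit theorem for continuous martingales completes the proof of (i).
\end{proof}

\begin{remark}[Some condition on the noise is necessary]
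If the $\xi^i$ are constant, which includes the deterministic case, then $B_{\xi^i}=0$ in \eqref{Bv}. So $M$ and $w$ are conserved and condensation never occurs. If all the $\xi^i$ have period $L/n$ with $n\ge2$, a solution on the circle of length $L/n$ can be repeated $n$ times to give a solution on $\T$. It never approaches a single peakon. When Theorem \ref{main} applies on the shorter circle, it approaches a train of $n$ equal peakons.

On the other hand, $\cU$ contains every sufficiently long finite truncation of a complete family, and every small perturbation of the pair $(\cos\omega x,\sin\omega x)$. Nonpositive momentum is treated by the reflection $(u,x)\mapsto(-u,-x)$, which preserves both classes of noise.
\end{remark}

\begin{remark}[Synchronization and soliton turbulence]
Stochastic flows with negative Lyapunov exponents concentrate passively transported mass at random points \cite{LJ,Bax}. Our scheme of proof, local contraction combined with recurrence, is borrowed from that theory. Its results do not apply here, because the flow also carries the self-induced velocity $u$, which becomes exponentially larger than the noise.

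The survival of a single large soliton in a non-integrable wave system on a bounded domain was predicted on physical and numerical grounds in \cite{ZPSY,JJ}. Theorem \ref{main} proves a statement of this kind in a model where integrability is broken by noise.
\end{remark}

\begin{remark}
Two questions on the circle are not answered here. The first concerns momentum which changes sign, for which solutions have to be continued through wave breaking and the $I_n$ are no longer nonnegative. The second is whether Theorem \ref{main} holds for every non-constant noise without a shorter period, for instance for a single vector field. For such a noise, Proposition \ref{capture} gives condensation at the same rates, with probability close to one, for all sufficiently tall and narrow data. What is missing is the recurrence supplied by Lemmas \ref{shape} and \ref{growth}.
\end{remark}

\end{document}
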